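\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\bk}{{\mathbf k}}
\newcommand{\bK}{{\mathbf K}}
\newcommand{\bn}{{\mathbf n}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\hs}{{*}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

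\begin{document}

\title{\bf Localized Modes in a Spectral Gap at a Commensurate Interface of Two Planar Crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the operator $-\Delta+V$ in the plane, where $V$ equals one periodic potential on the left of a line and another one on its right. The two potentials have the same lattice, and the line has a lattice direction. Such an interface is expected to guide waves but never to trap them. We show that it can trap them. We construct smooth real potentials for which the operator has an eigenvalue of infinite multiplicity inside a common spectral gap of the two crystals, with exponentially decaying eigenfunctions. A band of surface states is thus exactly flat over the whole Brillouin zone. The potentials are derived from self-polar convex surfaces. At one energy they possess a hidden symmetry, which turns the parity of the number of solutions of the $C^1$-matching problem into a homotopy invariant. We make this parity odd by deforming a potential of Liouville type whose Bloch solutions are given by elliptic functions.
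\end{abstract}

\section{Introduction}\label{S:intro}

Which defects of a periodic medium trap waves is a basic question about the operator $L=-\Delta+V$. A perfectly periodic potential produces no eigenvalues, by the theorem of Thomas \cite{Th}. On the line, an interface between two periodic potentials can produce eigenvalues in the common spectral gaps. These were analyzed by Korotyaev \cite{Kor} and by Dohnal, Plum \& Reichel \cite{DPR}, who treat the problem as a $C^1$-matching of the decaying solutions from the two sides.

In the plane, suppose that the two media share a period along the interface. There is then one matching problem for each quasimomentum $\eta$ in that direction, and the eigenvalues of these problems form surface bands $\lambda(\eta)$, see Davies \& Simon \cite{DS} and Hempel \& Kohlmann \cite{HK}. A mode localized in both directions exists only if $\lambda(\eta)$ is constant on a set of positive measure. The common expectation is that this never happens, so that waves bound to a periodic defect always travel along it; see the discussions in Kuchment \cite{K01} and Hoang \& Radosz \cite{HR}. The argument of Thomas does not apply, because the operators at fixed $\eta$ have essential spectrum.

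The expectation has been confirmed in several situations. Filonov \& Klopp \cite{FK} treat potentials which decay superexponentially away from the interface. Hoang \& Radosz \cite{HR} exclude eigenvalues for a line defect of finite width with the \emph{same} planar crystal on both sides; they work with the Helmholtz equation and note that the method covers Schr\"odinger operators. Dohnal \& Lochmann \cite{DL} exclude eigenvalues when the potential on each side varies only parallel to the interface. Flat edge bands do occur in the tight-binding model of graphene, see Fefferman et al.\ \cite{FFW}. They rest on a sublattice symmetry which a Schr\"odinger operator does not have, and for the continuum model Fefferman \& Weinstein \cite{FW} obtain flatness only in the strong binding limit. The interface of two \emph{different} crystals, which is the direct planar counterpart of \cite{DPR}, is covered by none of these results. We show that there the expectation is false.

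Precisely, we study the eigenvalue problem
\begin{equation}\label{E:prob}
L\psi=\lambda\psi,\qquad L=-\Delta+V,\qquad V=\chi_{\{x<0\}}V_-+\chi_{\{x\ge0\}}V_+,\qquad (x,y)\in\R^2,
\end{equation}
where $V_\pm$ are real, smooth and periodic with respect to the same rectangular lattice. Our result, Theorem \ref{T:main}, can be put as follows.
\begin{quotation}
\noindent\textit{The potentials $V_\pm$ can be chosen so that $\lambda=0$ lies in a spectral gap of both $-\Delta+V_-$ and $-\Delta+V_+$ and is an eigenvalue of $L$ of infinite multiplicity, with exponentially decaying eigenfunctions.}
\end{quotation}
The potential $V$ is smooth and exactly periodic on each half-plane, and $V_+-V_-$ may be taken arbitrarily small. Thus a commensurate interface can destroy absolute continuity of the spectrum, and the theorem of \cite{HR} does not extend to two different crystals.

The proof replaces the missing sublattice symmetry by a symmetry which exists at one energy only. A convex surface in $\R^3$ defines a Schr\"odinger equation through the Lelieuvre formula \cite{NS}. Passing to the polar surface transforms its solutions by a threefold Moutard transformation \cite{Mou,TT}, a relative of Keller's duality for planar conductors \cite{Ke}. If the polar surface is a mirror image of the original one, we obtain a \emph{symmetric} bilinear form on Cauchy data for which the decaying solutions are isotropic. The dimension of the intersection of two maximal isotropic subspaces is stable modulo two. This is the principle behind Mumford's theorem on theta characteristics \cite{Mum} and Kitaev's Majorana modes \cite{Kit}. Our starting crystal comes from a branched cover of the sphere. The description of its solutions is a form of the results of Montiel \& Ros \cite{MR} and Ejiri \& Kotani \cite{EK}; see Krichever \& Nekrasov \cite{KN} for related reducible Fermi curves. We open a gap at its conical points by a modulation of Kekul\'e type, guided by the vortex zero modes of Jackiw \& Rossi \cite{JR} and Hou et al.\ \cite{HCM}. What is new is that such a symmetry holds exactly for a class of scalar potentials which is flexible enough to be modified on one half-plane alone.

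In Section \ref{S:bulk} we introduce the symmetry, determine the Bloch solutions of the starting crystal, and deform it so as to move its conical points and then to open a gap. In Section \ref{S:interf} we study the matching problem, compute its parity and prove the theorem.

\section{Spectrum of the Interface-Free Problem}\label{S:bulk}

We write $z=x+iy$. A number $p>0$ will be fixed in Lemma \ref{L:A}. A \emph{crystal of period} $P\in\N$ is a real $C^\infty$ function $V$ with the periods $1$ and $iPp$. A \emph{solution} always means a solution of $\Delta u=Vu$. For $\bk=(k,\eta)\in\C^2$ let $L(\bk)$ be $-\Delta+V$ with the conditions
\begin{equation}\label{E:bloch}
u(z+1)=e^{ik}u(z),\qquad u(z+iPp)=e^{iP\eta}u(z).
\end{equation}
It becomes an analytic family when the factor $e^{i(kx+\eta y/p)}$ is split off. Elements of its kernel are called Bloch solutions, and scalar products of Bloch functions are mean values. Let $Z(V)$ be the set of real $\bk$ with $\ker L(\bk)\ne0$. Then $0\in\sigma(-\Delta+V)$ if and only if $Z(V)\neq\emptyset$. If $P$ is replaced by a multiple $P'$, then $L(k,\eta)$ is replaced by the direct sum of the operators $L(k,\eta+2\pi j/P')$, $0\le j<P'/P$.

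We need two standard facts on periodic problems in a cylinder, see \cite[Ch.~5]{K93} and \cite[Ch.~3]{NP}. Fix $\eta\in\R$ and consider functions satisfying the second condition in \eqref{E:bloch}. Let $\cC_\eta=H^{1/2}\times H^{-1/2}$ be the space of their Cauchy data $(u,u_x)$ on $x=0$. Let $\cL^\pm_\delta\subset\cC_\eta$ consist of the data of the solutions on $\pm x>0$ that lie in $e^{\delta x}H^1$ of a period strip. The numbers $e^{ik}$ with $\ker L(k,\eta)\neq0$ are the \emph{multipliers}. They form a discrete subset of $\C\setminus\{0\}$, symmetric with respect to the unit circle. Put $Tu=u(\cdot+1)$.
\begin{itemize}
\item[(F1)] If no multiplier has modulus $e^\delta$, then $\cC_\eta=\cL^+_\delta\oplus\cL^-_\delta$. The corresponding projection depends smoothly on $V$ and $\eta$, and the projections of two crystals differ by a compact operator.
\item[(F2)] If $\delta>0$ and no multiplier has modulus $e^{\pm\delta}$, then $\cC_\eta=\cL^+_{-\delta}\oplus\cE\oplus\cL^-_\delta$. Here $\cE$ is the finite-dimensional sum of the root spaces of $T$, acting on global solutions, for the multipliers of modulus between $e^{-\delta}$ and $e^\delta$. It depends smoothly on $V$ and $\eta$. If there is no multiplier of modulus $1$, then $\cL_0^+$ is the sum of $\cL^+_{-\delta}$ and the part of $\cE$ which decays as $x\to\infty$.
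\end{itemize}
(In (F1) the projection is found by solving the equation with prescribed jumps on $x=0$. Two such solutions with equal jumps differ by a function in $H^2_{\rm loc}$, which gives the compactness.)

\subsection{Potentials with a Hidden Symmetry}

Let $\hs dx=dy$, $\hs dy=-dx$ and $\Omega(u,v)=u\,\hs dv-v\,\hs du$. This form is closed if and only if $u\Delta v=v\Delta u$. A \emph{frame} is a pair of smooth $\R^3$-valued functions $(N,Y)$ with
\begin{equation}\label{E:frame}
dY=N\times\hs dN,\qquad \tau:=N\cdot Y>0 .
\end{equation}
Since $N\times\Delta N=0$ and $N\neq0$, we have $\Delta N=VN$ with a smooth real function $V$, the \emph{potential} of the frame. Pulling back by a holomorphic function $f$ gives again a frame and multiplies the potential by $|f'|^2$. With $(N,Y)$ also $(cN,c^2Y)$, $c>0$, is a frame; we call it the frame \emph{rescaled by} $c$. The \emph{dual} of $(N,Y)$ is
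\[
(N^\sharp,Y^\sharp)=(Y/\tau,\,N/\tau).
\]
The dual of the dual is the original pair, and dualizing inverts a rescaling factor.

\begin{lemma}\label{L:dual}
The dual is a frame; denote its potential by $V^\sharp$. Let $u$ be a solution for $V$, let $dX=\Omega(N,u)$, and put $Ju=N^\sharp\cdot X$. Then $Ju$ is a solution for $V^\sharp$, and
\begin{equation}\label{E:prim}
\Omega(N^\sharp,Ju)=d\,(X\times Y^\sharp-uN^\sharp).
\end{equation}
If $J^\sharp$ is formed in the same way from the dual frame and this primitive, then $J^\sharp Ju=-u$. For any solution $w$ for $V^\sharp$, with $dX'=\Omega(N^\sharp,w)$ and $J^\sharp w=N\cdot X'$, we have
\begin{equation}\label{E:exact}
\Omega(Ju,w)+\Omega(J^\sharp w,u)=d\,(X\cdot X'+uw).
\end{equation}
\end{lemma}

\begin{proof}
From $N\cdot dY=0$ we get $Y\cdot dN=d\tau$. Hence
\[
N^\sharp\times\hs dN^\sharp=\tau^{-2}\,Y\times\hs dY=-\tau^{-2}\,Y\times(N\times dN)=d(N/\tau),
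\]
and $N^\sharp\cdot Y^\sharp=1/\tau>0$. Next, $N^\sharp\cdot dX=\tau\,\hs d(u/\tau)$, so that
\begin{equation}\label{E:dJ}
\hs dJu=X\cdot\hs dN^\sharp-\tau\,d(u/\tau).
\end{equation}
Therefore $\Omega(N^\sharp,Ju)=X\times dY^\sharp-Y\,d(u/\tau)$. Since $dX\times Y^\sharp=(u/\tau)\,dY$, this is \eqref{E:prim}. The form is thus closed, so $Ju$ is a solution, and $N\cdot(X\times Y^\sharp-uN^\sharp)=-u$. Finally, \eqref{E:dJ} gives $\Omega(Ju,w)=X\cdot dX'+\tau w\,d(u/\tau)$. Adding the same formula for the dual frame yields \eqref{E:exact}.
\end{proof}

Let $\cR z=\bar z$ and $S={\rm diag}(1,1,-1)$. Since $\cR$ reverses $\hs$ and $S$ reverses $\times$, the pair $(SN,SY)\circ\cR$ is a frame. We call a frame on $\C$ \emph{symmetric} if
\begin{equation}\label{E:sym}
\begin{gathered}
(N^\sharp,Y^\sharp)=(SN,SY)\circ\cR,\\
(N,Y)(z+1)=(ON,OY)(z),\qquad (N,Y)(z+iPp)=(\Lambda N,\Lambda^2Y)(z)
\end{gathered}
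\end{equation}
for some $\Lambda>0$ and some rotation $O$ about the third axis. Its potential is then a crystal of period $P$, and $V^\sharp=V\circ\cR$.

\begin{lemma}\label{L:Q}
For a symmetric frame and real $\eta$ with $e^{iP\eta}\neq1$ there is a bounded symmetric bilinear form $Q$ on $\cC_\eta$ which identifies $\cC_\eta$ with its dual space. It depends smoothly on $\eta$ and on the frame near $x=0$, and on nothing else. For global solutions $Q(Tu,Tv)=Q(u,v)$. The spaces $\cL^+_{-\delta}$ and $\cL^-_\delta$ with $\delta\ge0$ are isotropic, and in {\rm(F2)} both are $Q$-orthogonal to $\cE$.
\end{lemma}

\begin{proof}
Let $u$ be an $\eta$-quasiperiodic solution in a vertical strip. There is exactly one primitive $X=X_u$ with $X(z+iPp)=\Lambda e^{iP\eta}X(z)$. With this choice $Ju$ is $\eta$-quasiperiodic, the primitive in \eqref{E:prim} is normalized in the same way for the dual frame, and $J$ commutes with $T$. The function $Mu=(Ju)\circ\cR$ is a solution for $V$ with quasimomentum $-\eta$. For a second solution $v$ the normalized primitive of $\Omega(N^\sharp,v\circ\cR)$ is $-SX_v\circ\cR$, whence
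\begin{equation}\label{E:JR}
J^\sharp(v\circ\cR)=-(Jv)\circ\cR=-Mv.
\end{equation}
Taking $v=Mu$ we find $M^2u=u$. Define
\[
Q(u,v)=\int_0^{Pp}\big(Mu\;v_x-v\,(Mu)_x\big)\,dy .
\]
This does not depend on $x$. We integrate \eqref{E:exact} with $w=v\circ\cR$ over a vertical period. The function $X\cdot X'+uw$ is periodic in $y$, so \eqref{E:JR} gives $Q(u,v)-Q(v,u)=0$.

On a vertical line, $X$ is the normalized primitive of $Nu_x-uN_x$, and
\[
Ju=N^\sharp\cdot X,\qquad (Ju)_x=X\cdot N_x^\sharp-\tau\,(u/\tau)_y
\]
by \eqref{E:dJ}. These formulas define a bounded operator $M:\cC_\eta\to\cC_{-\eta}$. The restriction of \eqref{E:exact} to the line uses nothing else, so $Q$ is symmetric on all of $\cC_\eta$. By (F1) the identity $M^2=1$ holds on all of $\cC_\eta$ as well, and so $Q$ is nondegenerate in the stated sense. The norm of $M$ is the same on all lines $x\in\Z$. Letting $x\to\pm\infty$ proves the remaining assertions.
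\end{proof}

\subsection{The Reference Potential}\label{S:ref}

Let $\zeta=e^{s+i\omega}$ and
\[
\bn=\frac{(2\re\zeta,\,2\im\zeta,\,1-|\zeta|^2)}{1+|\zeta|^2}=(\sech s\cos\omega,\ \sech s\sin\omega,\ -\tanh s).
\]
We write $\bn(\zeta)$ or $\bn(s,\omega)$. Since $\bn\times\bn_s=\bn_\omega$ and $\bn\times\bn_\omega=-\bn_s$, the pair $(\bn,\bn)$ is a frame on the Riemann sphere. It equals its dual, and $\bn(1/\bar\zeta)=S\bn(\zeta)$. We shall pull it back by a suitable meromorphic function.

Let $\Gamma=\Z+ip\Z$ and $P=1$. For real $\bk\ne0$ (modulo $2\pi$) there is a unique meromorphic function $g_\bk$ satisfying \eqref{E:bloch} whose only poles are simple poles on $\Gamma$, with residue $1$ at the origin. This classical elliptic function of the second kind is analytic in $\bk$. Let $A(\bk)$ be the coefficient of $z$ in its Laurent series at $0$. For $0<k<2\pi$ we have
\begin{equation}\label{E:g}
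g_\bk(z)=\sum_{n\in\Z}e^{in\eta}r_k(z-inp),\qquad r_k(z)=\frac{2\pi i\,e^{ikz}}{e^{2\pi iz}-1},
\end{equation}
and therefore
\begin{gather*}
A(\bk)=\frac{\pi^2}6-\frac{(k-\pi)^2}2+\sum_{n\ge1}\big(e^{-in\eta}a_n(k)+e^{in\eta}a_n(2\pi-k)\big),\\
a_n(k)=2\pi\sum_{j\ge0}(k+2\pi j)e^{-(k+2\pi j)np}.
\end{gather*}
In particular $A(-\bk)=A(\bk)$. Put $\bK=(\pi,1)$ and $\kappa=A(\bK)\in\R$.

\begin{lemma}\label{L:A}
If $p$ is large, the real solutions of $A(\bk)=\kappa$ are $\pm\bK$ and $\pm\bk_0$, where $\bk_0=(k_0,0)$ and $0<k_0<\pi$. At each of them one partial derivative of $A$ is real, the other is purely imaginary, and neither vanishes.
\end{lemma}

\begin{proof}
Let $d^2=2\pi^2e^{-\pi p}$, so that $\kappa=\pi^2/6+O(d^2)$. The series in $A$ is $O(1/p)$ uniformly, by continuity also for $k=0$. Hence a solution has $|k-\pi|<1$. There the series is $O(e^{-2p})$, which gives $k-\pi=O(e^{-p})$. There in turn it is $O(d^2)$. So $k=\pi+d\,t$ with bounded $t$. For bounded $t$ and $p\to\infty$,
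\begin{align*}
\re A-\kappa&=d^2\big(-t^2/2+2\cos\eta-2\cos1+o(1)\big),\\
\im A&=\sum_{n\ge1}\big(a_n(2\pi-k)-a_n(k)\big)\sin n\eta=2pd^3\,t\sin\eta\,(1+o(1)),
\end{align*}
where the first error is small in $C^1$ with respect to $(t,\eta)$. Thus $t=0$ or $\eta\in\{0,\pi\}$. On $t=0$ the first expression has the simple zeros $\eta=\pm1$. On $\eta=0$ it has two simple zeros $t\neq0$, and on $\eta=\pi$ it has none. The claim on the derivatives follows because $\re A$ is even in $t$ and in $\eta$.
\end{proof}

We fix such a $p$, large enough also for \eqref{E:periods} below. The function $g_{\bk_0}$ has one zero per cell. By \eqref{E:g} it is purely imaginary on the imaginary axis, where it changes sign between $0$ and $ip$. So the zero is $iy_1$ with $0<y_1<p$. The product $g_{\bk_0}(z)\overline{g_{\bk_0}(\bar z+iy_1)}$ is elliptic without poles, hence a positive constant. Let $f$ be the positive multiple of $g_{\bk_0}$ for which this constant is $1$. From now on we translate $f$ and all $g_\bk$ by a common vector, chosen so that
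\[
f\circ\cR=1/\bar f,\qquad\text{and the poles are } z_*+\Gamma\ \text{ with }\ \re z_*=\tfrac12,\quad 0<\im z_*<\tfrac p2 .
\]
The strips $\Sigma_n=\{np\le y\le np+p/2\}$ contain no zeros of $f$. We have $|f|=1$ on their boundary, and $|f|>1$ inside by the maximum principle. The reflection $z\mapsto1-\bar z$, followed by complex conjugation, maps $g_{(k,\eta)}$ to $-g_{(k,-\eta)}$ and $f$ to $-f$.

The frame $N=Y=\bn(f)$ is symmetric, with $\Lambda=1$ and with $O$ the rotation by $k_0$. Its potential is
\[
V_0=-\frac{8|f'|^2}{(1+|f|^2)^2},\qquad V_0\circ\cR=V_0 .
\]
Let $\cS$ be the space of all solutions for $V_0$ on $\C$, and let $\cN\subset\cS$ be spanned by the components of $N$. Let $\cG$ be the space of meromorphic functions $q$ which have at most simple poles, located at the poles of $f$, and for which $q\,df$ has no residues. The last condition says that at each point of $z_*+\Gamma$ the linear Laurent coefficient of $q$ is $\kappa$ times the residue. Thus $\cG$ contains $\cG_0={\rm span}\{1,f\}$. For $q\in\cG$ we put
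\[
F=\int q\,df,\qquad DF=q-\frac{2\bar fF}{1+|f|^2}.
\]
Near a pole we have $F=\sum_{m\le1}c_mf^{m+1}$, and with $f=e^{s+i\omega}$
\begin{equation}\label{E:local}
q=\sum_{m\le1}(m+1)c_mf^m,\qquad DF=\sum_{m\le1}c_m\,e^{m(s+i\omega)}(m-\tanh s).
\end{equation}
Hence $DF$ is smooth. The terms with $|m|\le1$ in $DF$ span $\cN$.

\begin{lemma}\label{L:sol}
The map $q\mapsto DF$ induces an isomorphism of $\cG/\cG_0$ onto a subspace $\cK$ of $\cS/\cN$, and it commutes with lattice translations. We have $\cS/\cN=\cK\oplus\overline\cK$, and composition with $\cR$ interchanges the two summands.
\end{lemma}

\begin{proof}
Use $\zeta=f$ as a local coordinate, and put $\theta=1+|\zeta|^2$. Then $\partial_{\bar\zeta}DF=-2F/\theta^2$ and $\partial_\zeta\partial_{\bar\zeta}DF=-2DF/\theta^2$, so $DF\in\cS$. Compatibility with translations holds because $f$ has unimodular multipliers. The operator $\theta^{-2}\partial_\zeta\theta^2\partial_\zeta$ maps $DF$ to $q_{\zeta\zeta}$ and annihilates all $\overline{DF}$, in particular $\cN$. So the map is injective and the sum is direct.

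Let $\nu=(1-\zeta^2,\,i(1+\zeta^2),\,-2\zeta)$. Then $\nu\cdot\bn=0$ and $D\nu=-2\bn$. Given $u\in\cS$ and $dX=\Omega(N,u)$, put $F_u=\nu(f)\cdot X$. From $\partial X=-i(N\partial u-u\partial N)$ and $\bar\partial X=i(N\bar\partial u-u\bar\partial N)$ we get
\[
\bar\partial F_u=0,\qquad \partial F_u=\big(\nu'(f)\cdot X+2iu\big)f'.
\]
Hence $dF_u/df\in\cG$, and
\[
DF_u=2iu-2Ju,\qquad \overline{DF_{\bar u}}=-2iu-2Ju .
\]
Subtracting shows that $\cK$ and $\overline\cK$ span $\cS/\cN$. It also follows that $J$, which is well defined on $\cS/\cN$, acts as $-i$ on $\cK$ and as $i$ on $\overline\cK$. By \eqref{E:JR} the reflection changes the sign of $J$.
\end{proof}

We call $0$ and $\pm\bk_0$ the \emph{frame points}. They are the quasimomenta of the solutions $N_3$ and $N_1\pm iN_2$. Consider any symmetric frame with $\Lambda=1$ and the same $O$. These three Bloch solutions carry no mean current, because $N_3$ is real, $\Omega(N_1,N_2)=dY_3$, and $Y_3$ is periodic. By first order perturbation theory we conclude:
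\begin{equation}\label{E:crit}
\text{if $0$ is a simple eigenvalue at a frame point, then its branch $\lambda(\bk)$ is critical there.}
\end{equation}

\begin{lemma}\label{L:ref}
We have $Z(V_0)=\{0,\pm\bk_0,\pm\bK\}$.
\begin{itemize}
\item[(a)] At each frame point the eigenvalue $0$ is simple, and $\lambda(\bk)$ has a definite Hessian.
\item[(b)] Let $\psi_\pm$ be the Bloch solution corresponding to $g_{\pm\bK}$. Then $(\psi_\pm,\overline{\psi_\mp})$ is a basis of $\ker L(\pm\bK)$. For real $\xi\neq0$ the matrix elements of $\xi\cdot\nabla_\bk L(\pm\bK)$ in this basis form the matrix $\pm{\sf v}(\xi)$, where ${\sf v}(\xi)$ is Hermitian, off-diagonal and invertible.
\end{itemize}
\end{lemma}

\begin{proof}
For $\gamma=(l,n)\in\Z^2$ let $T_\gamma u=u(\cdot+l+inp)$. Fix a real $\bk$ and put $E_\gamma=e^{-i\bk\cdot\gamma}T_\gamma-1$.

\smallskip\noindent
{\em Step 1: the common kernel of the $E_\gamma$ in $\cG/\cG_0$.} Let $E_\gamma q\in\cG_0$ for all $\gamma$. After adding an element of $\cG_0$, we may assume that $E_\gamma q$ has no component with quasimomentum different from $\bk$.

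If $\bk\neq0,\bk_0$, then $q$ is a Bloch function, hence a multiple of $g_\bk$. So the kernel has dimension one if $A(\bk)=\kappa$, and is trivial otherwise.

If $\bk=\bk_0$, then $E_\gamma q=i(\xi\cdot\gamma)g_{\bk_0}$ with some $\xi\in\C^2$. Hence $q=\xi\cdot\nabla_\bk g_{\bk_0}+cf$. This function belongs to $\cG$ exactly if $\xi\cdot\nabla A(\bk_0)=0$.

If $\bk=0$, then $q'$ is elliptic, hence a multiple of $\kappa-\wp(z-z_*)$. By Legendre's relation the periods of this function are
\begin{equation}\label{E:periods}
\xi_1=\kappa+\pi^2/3+O(e^{-2\pi p})\in\R\setminus\{0\},\qquad \xi_2=i(p\,\xi_1-2\pi)\neq0 .
\end{equation}

In the last two cases the kernel has dimension one, and $\xi_1/\xi_2$ is purely imaginary and nonzero. Away from the frame points, Bloch solutions are in bijection with the common kernel of the $E_\gamma$ in $\cS/\cN$. So Lemmas \ref{L:A} and \ref{L:sol} give $Z(V_0)$ and the bases in (b).

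\smallskip\noindent
{\em Step 2: proof of (a).} By conjugation it suffices to take $\bk\in\{0,\bk_0\}$. Let $N_\bk\in\cN$ be the Bloch solution with this quasimomentum, and let $\cU$ be the common kernel of the $E_\gamma$ in $\cS/\cN$. For $u\in\cU$ the $N_\bk$-component of $E_\gamma u$ is a linear function of $\gamma$, whose coefficient vector we call the growth vector of $u$. By Step 1 and Lemma \ref{L:sol}, $\cU$ is spanned by an element of $\cK$ with growth vector $(\xi_1,\xi_2)$ and by its mirror image in $\overline\cK$ with growth vector $(\xi_1,-\xi_2)$. These vectors are linearly independent. A Bloch solution has growth vector zero, so it lies in $\cN$. This proves simplicity.

Suppose that the Hessian vanishes in a real direction $\alpha\neq0$. By \eqref{E:crit}, $\lambda(\bk+t\alpha)=O(t^3)$. The first two $t$-derivatives $u,v$ of the eigenfunction at $t=0$ are then solutions, with
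\[
E_\gamma u=i(\alpha\cdot\gamma)N_\bk,\qquad E_\gamma v\equiv2i(\alpha\cdot\gamma)u\pmod\cN .
\]
The second relation also holds for the components of $u,v$ in $\cK$ and in $\overline\cK$. One component of $u$ is nonzero; let $\xi'$ be its growth vector. The $N_\bk$-component of the identity $E_\gamma E_{\gamma'}=E_{\gamma'}E_\gamma$, applied to the corresponding component of $v$, gives $(\alpha\cdot\gamma)(\xi'\cdot\gamma')=(\alpha\cdot\gamma')(\xi'\cdot\gamma)$. Hence $(\xi_1,\pm\xi_2)$ is proportional to the real vector $\alpha$, a contradiction.

\smallskip\noindent
{\em Step 3: proof of (b).} Let ${\sf v}(\xi)$ be the matrix at $\bK$, extended linearly to $\xi\in\C^2$. Let $\xi^0$ be tangent to the complex curve $A=\kappa$ at $\bK$, and hence also at $-\bK$. By Lemma \ref{L:A}, $\xi^0$ and $\overline{\xi^0}$ span $\C^2$. Along the curve $g_\bk$ belongs to $\cG$ and yields a Bloch solution. Differentiating shows that ${\sf v}(\xi^0)$ has first column zero. In the same way ${\sf v}(\overline{\xi^0})={\sf v}(\xi^0)^*$ has second column zero. So all ${\sf v}(\xi)$ are off-diagonal.

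If ${\sf v}(\xi)$ is singular for a real $\xi\neq0$, then it is zero. So there is a solution $v$ with $E_\gamma v=i(\xi\cdot\gamma)\psi_+$. As in Step 1, its component in $\cK$ is represented by $\xi\cdot\nabla_\bk g_\bK+cg_\bK\in\cG$. This forces $\xi\cdot\nabla A(\bK)=0$, contrary to Lemma \ref{L:A}. The matrix at $-\bK$ is obtained by complex conjugation.
\end{proof}

\subsection{Deformations of the Reference Potential}

We now replace pieces of the sphere by convex surfaces of revolution. Let $H(t)$ be a smooth function which is $C^2$-close to $1$, equals $1$ for $t\le0$, and has $H'$ supported in a fixed compact set. It serves as a support function. Put
\[
R_1=H+\cosh^2t\,H''+\sinh t\cosh t\,H',\qquad R_2=H-\sinh t\cosh t\,H' .
\]
Define $t=t(s)$ by $ds=\sqrt{R_1/R_2}\,dt$ and $t(0)=0$, and let
\begin{equation}\label{E:rot}
N=(R_1R_2)^{1/4}\,\bn(t,\omega),\qquad Y=H\,\bn(t,\omega)+\cosh^2t\,H'\,\bn_t(t,\omega).
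\end{equation}
Both $dY$ and $N\times\hs dN$ equal $R_1\bn_t\,dt+R_2\bn_\omega\,d\omega$, and $\tau=(R_1R_2)^{1/4}H>0$. So \eqref{E:rot} is a frame in the variable $s+i\omega$. On an interval where $H$ is constant, it is the sphere frame $\bn(s+{\rm const},\omega)$ rescaled by $H^{1/2}$. In particular it extends smoothly to $\zeta=\infty$.

For $H=1+\eps h$ we find $t=s-\frac\eps2\cosh^2s\,h'+O(\eps^2)$. The derivatives with respect to $\eps$ at $\eps=0$ are
\[
\dot N=-\dot N^\sharp=\big(\tfrac12h+\tfrac14\cosh^2s\,h''\big)\bn-\tfrac12\cosh^2s\,h'\,\bn_s .
\]
The potential equals $\Delta|N|/|N|-|\nabla(N/|N|)|^2$. Its derivative is therefore
\begin{equation}\label{E:w}
w=\big(\tfrac32h+\tfrac14\cosh^2s\,h''\big)'',
\end{equation}
and the derivative of the dual potential is $-w$.

Let $s=\log|f|$ on the strips $\Sigma_n$. Choose $s_0>0$ so small that $\{s<3s_0\}\cap\Sigma_n$ consists of two disjoint collars, along the lower and the upper boundary. Choose $s_1>3s_0+1$ so large that $\{s>s_1-1\}$ consists of disjoint discs around the poles, on which $1/f$ is a coordinate and which stay away from the line $x=0$. Let $h_0$ be smooth with $h_0=0$ for $t\le s_0$ and $h_0=1$ for $t\ge2s_0$. A real function $h_1\in C_c^\infty(s_1,\infty)$ will be chosen in Lemma \ref{L:coupling}.

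Given a small number $\beta$ and a small $P$-periodic sequence of \emph{amplitudes} $(\eps_n)_{n\in\Z}$, we build a frame in three steps.
\begin{itemize}
\item[(i)] On $\Sigma_n$ take the pull-back by $f$ of \eqref{E:rot} with $H=(1+\beta h_0)(1+\eps_nh_1)$.
\item[(ii)] On the upper collar replace this frame by its dual, rescaled by $1+\beta$. The two agree where $s$ is close to $3s_0$. Then rescale the frame on all of $\Sigma_n$ by $(1+\beta)^{2n}$.
\item[(iii)] On $\cR\Sigma_n$ define the frame by the first relation in \eqref{E:sym}.
\end{itemize}
On both sides of a line $y=jp/2$ the result is $\bn(f)$ rescaled by $(1+\beta)^j$. We have thus obtained a smooth symmetric frame with $\Lambda=(1+\beta)^{2P}$. We denote its potential by $V[\eps_n;\beta]$. It depends smoothly on the parameters, it is even in $x$, and $V[0;0]=V_0$. The following property is the reason for the construction:
\begin{equation}\label{E:local_change}
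\text{\it the frame outside the discs and their mirror images does not depend on $(\eps_n)$.}
\end{equation}

The parameter $\beta$ removes the frame points from the spectrum. Call a sequence $(\eps_n)$ \emph{regular} if at each frame point $\bk_*$ the eigenvalue $0$ of $V[\eps_n;0]$ is simple, and its continuation $\lambda(k,\eta,\beta)$ has a definite $3\times3$ Hessian at $(\bk_*,0)$. Regularity survives the passage to a multiple of the period, provided that $Z(V[\eps_n;0])$ has no other points on the lines $k=0,\pm k_0$.

\begin{lemma}\label{L:framepts}
The zero sequence is regular. For a regular sequence there is a neighborhood $U$ of the frame points with the following property. All nearby sequences of the same period are regular, and for these sequences and small $\beta$ the set $Z(V[\eps_n;\beta])\cap U$ consists of the frame points if $\beta=0$ and is empty if $\beta\neq0$.
\end{lemma}

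\begin{proof}
The functions $N_3$ and $N_1\pm iN_2$ are Bloch solutions with complex quasimomenta, so
\begin{equation}\label{E:complexzero}
\lambda\big(k_*,-2i\log(1+\beta),\beta\big)=0 .
\end{equation}
Together with \eqref{E:crit} this shows that $(\bk_*,0)$ is a critical point of $\lambda$ with value $0$, for every sequence for which the eigenvalue is simple. Simplicity and definiteness of the Hessian on a fixed neighborhood persist under small changes of the amplitudes. This proves the second assertion.

Now let $\eps_n=0$. The potential $V_0$ is even under $\cR$, so $\lambda_{k\eta}=0$. By \eqref{E:w} and (iii), $\partial_\beta V$ is odd under $\cR$. Hence $\lambda_\beta(k,0,0)=0$ and $\lambda_{k\beta}=0$. Differentiating \eqref{E:complexzero} twice gives $\lambda_{\beta\beta}-4i\lambda_{\eta\beta}-4\lambda_{\eta\eta}=0$. The derivatives of $\lambda$ are real, so $\lambda_{\eta\beta}=0$ and $\lambda_{\beta\beta}=4\lambda_{\eta\eta}$. The Hessian is diagonal, and it is definite by Lemma \ref{L:ref}(a).
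\end{proof}

The amplitudes act on the conical points $\pm\bK$. Let $w_n$ equal $|f'/f|^2w(s)$ on the discs in $\Sigma_n$, with $h=h_1$ in \eqref{E:w}, and let it vanish elsewhere. For $\eps_n=\eps\cos(\vartheta n+\varphi)$ we have
\begin{equation}\label{E:W}
\begin{gathered}
V[\eps_n;0]=V_0+\eps\big(W_\vartheta+\overline{W_\vartheta}\big)+O(\eps^2),\\
W_\vartheta=\frac12\sum_n\big(e^{i(\vartheta n+\varphi)}w_n-e^{-i(\vartheta n+\varphi)}w_n\circ\cR\big),
\end{gathered}
\end{equation}
with an error that is uniform in $z$ and $\vartheta$. Multiplication by $W_\vartheta$ raises $\eta$ by $\vartheta$. In particular $W_2$ takes the quasimomentum $-\bK$ to $\bK$.

\begin{lemma}\label{L:coupling}
One can choose $h_1$ and $\varphi$ so that the matrix elements of $W_2$ between the bases of Lemma \ref{L:ref}(b) form the matrix $m_0I$ with $m_0\neq0$.
\end{lemma}

\begin{proof}
Both diagonal entries equal the mean of $W_2\overline{\psi_+}\psi_-$. The off-diagonal entries are the means of $W_2\psi_-^2$ and $W_2\overline{\psi_+}{}^2$.

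In the variables $(s,\omega)$ we have $w\,\bn=(\Delta+2\sech^2s)\dot N$, and $\dot N$ has compact support. By Green's formula, $\int w\,uv\,ds\,d\omega=0$ whenever $u\in\cN$ and $v$ is a solution. If $u$ and $v$ are both of the form \eqref{E:local}, then only terms with $|m|\le1$ survive the integration over $\omega$. So the integral vanishes in this case too, and likewise for the conjugates. By Lemma \ref{L:sol} the same holds with $w_n\circ\cR$ in place of $w_n$. Thus the off-diagonal entries are zero.

The diagonal entry has the form $e^{i\varphi}m_1+e^{-i\varphi}m_2$. Let $c_m^\pm$ be the coefficients of $\psi_\pm$ in \eqref{E:local}. Then $m_1$ is a nonzero multiple of
\[
\int w\,\Phi\,ds=\int h_1\Big(\tfrac32\Phi''+\tfrac14(\cosh^2s\,\Phi'')''\Big)ds,\qquad
\Phi=\sum_{m\le-2}\overline{c_m^+}\,c_m^-\,e^{2ms}(m-\tanh s)^2 .
\]
The reflection $z\mapsto1-\bar z$ shows that $|c_m^+|=|c_m^-|$ for $m\le-2$. These coefficients do not all vanish, since $g_\bK\notin\cG_0$. Let $m\le-2$ be the largest index with $c_m^+\neq0$. As $s\to\infty$, the factor of $h_1$ in the last integral is asymptotic to a nonzero multiple of $m^2(m+1)^2e^{(2m+2)s}$. Hence $m_1\neq0$ for some $h_1$, and then $m_0\neq0$ for some $\varphi$.
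\end{proof}

We fix $h_1$ and $\varphi$ accordingly. A modulation which is slightly out of resonance moves the conical points without destroying them.

\begin{lemma}\label{L:move}
There are $P_1\in\N$ and $\vartheta\in2\pi P_1^{-1}\Z$ such that the crystals $V^\eps=V[\eps\cos(\vartheta n+\varphi);0]$ of period $P_1$ have the following properties for small $\eps$.
\begin{itemize}
\item[(a)] $Z(V^\eps)$ consists of the frame points and of $(\pi,\pm K_\eps)$, where $K_\eps$ is smooth in $\eps$ and $K_0=1$. The kernel at $(\pi,\pm K_\eps)$ is two-dimensional.
\item[(b)] For small $\delta$ and $(\eta,\eps)$ near $(1,0)$, the space $\cE$ in {\rm(F2)} is the sum of two $Q$-isotropic lines $\ell_\pm$ which depend smoothly on $(\eta,\eps)$. On $\ell_\pm$ we have $T=-e^{\pm\rho}$, where $\rho$ is real and has the sign of $\eta-K_\eps$.
\item[(c)] $K_\eps$ is not constant in any neighborhood of $\eps=0$.
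\end{itemize}
\end{lemma}

\begin{proof}
Parts (a) and (b) hold for every $P_1$ and $\vartheta$. Since $\pi$ is irrational, the five points of $Z(V_0)$ remain distinct for the period $P_1$, and $e^{iP_1\eta}\neq1$ near $\eta=1$. At $(\eta,\eps)=(1,0)$ the only multiplier of modulus one is $-1$. It has no Jordan chains, because ${\sf v}(1,0)$ is invertible. So $\dim\cE=2$ and $T=-1$ on $\cE$.

By (F2) and Lemma \ref{L:Q}, $Q$ is nondegenerate on $\cE$ for nearby parameters. It has exactly two isotropic lines $\ell_\pm$, and they vary smoothly. The map $T$ preserves $Q$ and is close to $-1$. So it preserves each line and acts by $-e^{\pm\rho}$ with a small smooth function $\rho(\eta,\eps)$.

The symmetry of the multipliers gives $\rho\in\R\cup i\R$. For $\eps=0$ one multiplier is $e^{ik}$ with $A(k,\eta)=\kappa$. By Lemma \ref{L:A}, $\partial_\eta\rho(1,0)$ is real and nonzero, and we label the lines so that it is positive. For small $\eps$ the curve $\eta\mapsto\rho(\eta,\eps)$ lies in $\R\cup i\R$ and has a nearly real tangent. Hence it lies in $\R$. It has a unique simple zero $K_\eps$, and there $T=-1$ on $\cE$. This proves (b) and describes $Z(V^\eps)$ near $\bK$. Conjugation gives the same near $-\bK$, and Lemma \ref{L:framepts} applies near the frame points. Elsewhere $L(\bk)$ stays invertible. This proves (a).

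Suppose that $K_\eps\equiv1$ near $\eps=0$. Let $\Pi_0$ be the projection onto the kernel of $L(\bK)$ for $V_0$. The Schur complement on its range then vanishes identically in $\eps$. Let $\vartheta\neq2$ be close to $2$. By \eqref{E:W} the coefficient of $\eps^2$ in the Schur complement is
\[
-\Pi_0W_\vartheta\,L(\pi,1-\vartheta)^{-1}\,\overline{W_\vartheta}\,\Pi_0-\Pi_0\overline{W_\vartheta}\,L(\pi,1+\vartheta)^{-1}\,W_\vartheta\Pi_0+O(1).
\]
Here the inverses refer to $V_0$ with period $1$, and the error is uniform in $\vartheta$. As $\vartheta\to2$ the second term stays bounded, since $(\pi,3)\notin Z(V_0)$. By Lemmas \ref{L:ref}(b) and \ref{L:coupling} the first term has the matrix $-|m_0|^2(\vartheta-2)^{-1}{\sf v}(0,1)^{-1}+O(1)$. So the coefficient is nonzero if $\vartheta$ is a rational multiple of $2\pi$ sufficiently close to $2$. This choice gives (c).
\end{proof}

A second, exactly resonant modulation opens a gap.

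\begin{lemma}\label{L:gap}
Let $\eps$ be sufficiently small, and let $P$ be a multiple of $P_1$ with $K_\eps\in\pi P^{-1}\Z$. Put
\[
V^{\eps,\mu,\beta}=V\big[\eps\cos(\vartheta n+\varphi)+\mu\cos(2K_\eps n+\varphi);\,\beta\big].
\]
Then $Z(V^{\eps,\mu,\beta})=\emptyset$ if first $\mu\neq0$ and then $\beta\neq0$ are chosen small enough. The required smallness of $\eps$ does not depend on $P$.
\end{lemma}

\begin{proof}
The amplitudes have period $P$. For this period the points $(\pi,\pm K_\eps)$ coincide, and $V^\eps$ has a four-dimensional kernel there. For $\beta=0$ the Schur complement on this kernel at $\bk=(\pi,K_\eps)+\xi$ is
\[
B_\eps(\xi,\mu)+O(|\xi|^2+\mu^2),
\]
where $B_\eps$ is linear in $(\xi,\mu)\in\R^3$.

The kernels at $(\pi,\pm K_\eps)$ for the period $P_1$ depend continuously on $\eps$. They have bases which, after multiplication by $e^{\mp i(K_\eps-1)y/p}$, converge in $C^1(\R^2)$ to the bases of Lemma \ref{L:ref}(b) as $\eps\to0$. Moreover, $\partial_\mu V=W_{2K_\eps}+\overline{W_{2K_\eps}}+O(\eps)$ at $\mu=0$, uniformly in $z$. The nonresonant terms have mean zero, because $2K_\eps,4K_\eps\notin2\pi\Z$. Hence, uniformly in $P$,
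\[
B_\eps(\xi,\mu)\longrightarrow\begin{pmatrix}{\sf v}(\xi)&\mu\,m_0I\\ \mu\,\overline{m_0}I&-{\sf v}(\xi)\end{pmatrix}\qquad(\eps\to0).
\]
The square of this matrix is $|\det{\sf v}(\xi)|+\mu^2|m_0|^2$ times the identity. So for small $\eps$ the matrix $B_\eps$ is invertible on the unit sphere of $\R^3$. Consequently, for small $\mu\neq0$, the set $Z(V^{\eps,\mu,0})$ does not meet a fixed neighborhood of $(\pi,K_\eps)$.

By Lemmas \ref{L:framepts} and \ref{L:move}(a), the amplitudes of $V^\eps$ are regular, also for the period $P$. Thus for small $\mu\neq0$ the set $Z(V^{\eps,\mu,0})$ consists of the frame points, and the amplitudes are still regular. One more application of Lemma \ref{L:framepts} removes these points.
\end{proof}

\section{Interface Problems}\label{S:interf}

Let $V_\pm$ be crystals of period $P$, and let $L$ be the operator in \eqref{E:prob} with domain $H^2(\R^2)$. It is the direct integral of the operators $L_\eta$, which act on a period strip with the second condition in \eqref{E:bloch}. Suppose that neither crystal has a multiplier of modulus one at $\eta$. Then $0$ is not in the essential spectrum of $L_\eta$. As on the line, an eigenfunction is obtained by matching decaying solutions from the two sides, so
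\begin{equation}\label{E:match}
\ker L_\eta\cong\cL_0^+(V_+)\cap\cL_0^-(V_-).
\end{equation}
By (F1) these two spaces form a Fredholm pair: their intersection has finite dimension, and their sum is closed and has finite codimension.

\subsection{Parity of the Matching Problem}

Suppose that $V_\pm$ come from symmetric frames which agree near $x=0$, and that $e^{iP\eta}\neq1$. Then both frames define the same form $Q$. We call a subspace \emph{Lagrangian} if it equals its $Q$-orthogonal complement. A closed isotropic subspace with a closed isotropic complement is Lagrangian. By (F1) and Lemma \ref{L:Q} this applies to both spaces in \eqref{E:match}. The next lemma is a Hilbert space version of a classical fact, cf.\ \cite{Mum}.

\begin{lemma}\label{L:parity}
Let $\cL,\cL'$ be a Fredholm pair of Lagrangian subspaces.
\begin{itemize}
\item[(a)] The parity of $\dim(\cL\cap\cL')$ is constant under continuous deformations of $Q,\cL,\cL'$ within this class.
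\item[(b)] If $\cL''$ is Lagrangian and $\cL\cap\cL''$ has codimension one in $\cL$ and in $\cL''$, then $\dim(\cL\cap\cL')$ and $\dim(\cL''\cap\cL')$ have opposite parities.
\end{itemize}
\end{lemma}

\begin{proof}
In finite dimension the Lagrangian subspaces form two connected families. Two of them lie in the same family exactly if their intersection has even codimension in each. This gives both claims.

In general, the pairing $Q:\cL\times\cL'\to\C$ is Fredholm. So there are closed subspaces $\cI\subset\cL$ and $\cI'\subset\cL'$ of finite codimension which $Q$ puts in perfect duality. For (b) we may take $\cI\subset\cL\cap\cL''$. The whole space is the $Q$-orthogonal direct sum of $\cI\oplus\cI'$ and a finite-dimensional space $\cW$. A Lagrangian subspace containing $\cI$ lies in $\cI^\perp=\cI\oplus\cW$, so it is the sum of $\cI$ and a Lagrangian subspace of $\cW$. The same holds for $\cI'$, and the intersection of two such subspaces lies in $\cW$. Under a small deformation $\cI$, $\cI'$ and $\cW$ can be chosen to vary continuously. Both claims are thereby reduced to $\cW$.
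\end{proof}

By Lemma \ref{L:move}(c) there are intervals of $\eps$, arbitrarily close to $0$, on which $K_\eps$ is strictly monotone. We take one on which Lemmas \ref{L:move} and \ref{L:gap} apply. If $P$ is a large multiple of $P_1$, this interval contains two points $\eps_\pm$ with
\begin{equation}\label{E:choice}
K_{\eps_-}=\frac{2j\pi}P,\qquad K_{\eps_+}=\frac{(2j+1)\pi}P
\end{equation}
for some integer $j$. From now on all crystals are regarded as having period $P$, and $\eta_*=\pi/(2P)$.

\begin{lemma}\label{L:odd}
For $V_\pm=V^{\eps_\pm}$ and $\eta=\eta_*$ neither crystal has a multiplier of modulus one, and $\dim\ker L_{\eta_*}$ is odd.
\end{lemma}

\begin{proof}
Keep $V_-$ fixed, and let the crystal on the right be $V^\eps$ with $\eps$ running from $\eps_-$ to $\eps_+$. By \eqref{E:local_change} the form $Q$ does not change. Modulo $2\pi/P$, the frame points have $\eta=0$, the number $K_\eps$ runs through $[0,\pi/P]$, and $-K_\eps$ runs through $[-\pi/P,0]$. By Lemma \ref{L:move}(a), $V^\eps$ has a multiplier of modulus one at $\eta_*$ for exactly one value $\eps_*$, namely when $K_\eps=(2j+\frac12)\pi/P$.

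For $\eps=\eps_-$ the two crystals agree, and the intersection \eqref{E:match} is trivial by (F1). By Lemma \ref{L:parity}(a) its dimension stays even until $\eps$ reaches $\eps_*$.

For $\eps$ near $\eps_*$ and small $\delta$, the space $\cE$ is the one of Lemma \ref{L:move}(b), taken at $\eta=K_{\eps_*}$. Passing from the period $P_1$ to $P$ multiplies $Q$ on it by $P/P_1$. The two spaces
\[
\cL^+_{-\delta}\oplus\ell_+\qquad\text{and}\qquad\cL^+_{-\delta}\oplus\ell_-
\]
are continuous in $\eps$ across $\eps_*$. They are Lagrangian, having the isotropic complements $\cL^-_\delta\oplus\ell_\mp$, and they meet in codimension one. Since $\rho$ changes sign at $\eps_*$, the space $\cL_0^+(V^\eps)$ equals one of them before $\eps_*$ and the other one after $\eps_*$. By Lemma \ref{L:parity}(b) the parity changes. It then stays odd up to $\eps_+$.
\end{proof}

\subsection{Point Spectrum in a Common Gap}

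\begin{theorem}\label{T:main}
There are real potentials $V_-,V_+\in C^\infty(\R^2)$, periodic with respect to the same lattice $\Z\times Pp\Z$, even in $x$ and equal near the line $x=0$, such that the operator $L$ in \eqref{E:prob} has the following properties.
\begin{itemize}
\item[(a)] The point $0$ belongs neither to $\sigma(-\Delta+V_-)$ nor to $\sigma(-\Delta+V_+)$.
\item[(b)] It is an eigenvalue of $L_\eta$ for every real $\eta$, and an eigenvalue of $L$ of infinite multiplicity.
\item[(c)] There is $c>0$ such that $\ker L$ is the closed span of eigenfunctions satisfying
\[
|\psi(x,y)|\le C_\psi\,e^{-c(|x|+|y|)} .
\]
\end{itemize}
Moreover, $\|V_+-V_-\|_{L^\infty}$ can be made arbitrarily small.
\end{theorem}

\begin{proof}
Take $\eps_\pm$ and $P$ as in \eqref{E:choice}, and put $V_\pm=V^{\eps_\pm,\mu,\beta}$ with the same small $\mu\neq0$ and $\beta\neq0$ on both sides. Lemma \ref{L:gap} gives (a). By \eqref{E:local_change} the two frames agree near $x=0$. Both potentials are as close to $V_0$ as we like.

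The form $Q$ and the spaces in \eqref{E:match} depend continuously on $(\eta,\mu,\beta)$ near $(\eta_*,0,0)$. By Lemmas \ref{L:odd} and \ref{L:parity}(a), $\dim\ker L_\eta$ is odd, and so nonzero, for all $\eta$ near $\eta_*$, provided that $\mu$ and $\beta$ are small enough.

By (a), the point $0$ is outside the essential spectrum of every $L_\eta$, $\eta\in\R$. Near each real $\eta$, the eigenvalues of $L_\eta$ close to $0$ and their eigenprojections are analytic functions \cite[Ch.~VII]{Kato}. The number of branches that vanish identically is therefore locally constant. So it is constant on $\R$, and it is positive. Hence $\ker L_\eta\neq0$ for all $\eta$, and the direct integral $\ker L$ has infinite dimension. This proves (b).

Let $\Pi_\eta$ be the eigenprojection of the vanishing branches. It is periodic and analytic in a complex neighborhood of the real $\eta$-axis. The orthogonal projection $\Pi$ onto $\ker L$ is the direct integral of the $\Pi_\eta$. Shifting the contour in the inverse Floquet transform shows that $e^{c|y|}\Pi\phi\in L^2$ for some $c>0$ and all compactly supported $\phi\in L^2$.

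Next let $\psi\in\ker L$, and let $\chi(x)$ be smooth with $\chi=0$ for $x<0$ and $\chi=1$ for $x>1$. Then $(-\Delta+V_+)(\chi\psi)$ is an $L^2$ function supported in $0\le x\le1$. By (a) and the Combes--Thomas estimate \cite{CT}, $e^{cx}\chi\psi\in L^2$ for small $c$. The same argument applies on the left. By the Cauchy--Schwarz inequality and local elliptic estimates, the functions $\Pi\phi$ satisfy the bound in (c) with a smaller $c$. They are dense in $\ker L$.
\end{proof}

\noindent
{\em Remark.} The gap containing $0$ is a finite one, since $V_\pm$ are close to $V_0\le0$ and so have negative spectrum. If the last two deformations are omitted, that is, if $\mu=\beta=0$, then Lemmas \ref{L:odd} and \ref{L:parity}(a) still give $\ker L_\eta\neq0$ for an interval of $\eta$. In that case $0$ is an eigenvalue of $L$ which lies in the spectra of both crystals.

\medskip\noindent
{\em Remark.} The potentials are special, and the theorem makes no claim about generic interfaces. We also do not claim that $0$ is isolated in $\sigma(L)$, since other surface bands may cross the flat one. The construction uses the conformal structure of the plane, and it needs a nonconstant crystal on each side. It does not decide the corresponding questions in higher dimensions, or for a planar crystal bordering on a constant potential.

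\begin{thebibliography}{99}\small

\bibitem{CT} J.~M. Combes and L.~Thomas. Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators. {\em Comm. Math. Phys.}, 34:251--270, 1973.

\bibitem{DS} E.~B. Davies and B.~Simon. Scattering theory for systems with different spatial asymptotics on the left and right. {\em Comm. Math. Phys.}, 63:277--301, 1978.

\bibitem{DL} T.~Dohnal and A.~Lochmann. Non-existence of eigenvalues and interface states for the Schr\"odinger operator with longitudinal interface potentials. arXiv:2611.34695, 2026.

\bibitem{DPR} T.~Dohnal, M.~Plum, and W.~Reichel. Localized modes of the linear periodic Schr\"odinger operator with a nonlocal perturbation. {\em SIAM J. Math. Anal.}, 41:1967--1993, 2009. arXiv:0811.4514.

\bibitem{EK} N.~Ejiri and M.~Kotani. Index and flat ends of minimal surfaces. {\em Tokyo J. Math.}, 16:37--48, 1993.

\bibitem{FFW} C.~L. Fefferman, S.~Fliss, and M.~I. Weinstein. Discrete honeycombs, rational edges and edge states. arXiv:2203.03775, 2022.

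\bibitem{FW} C.~L. Fefferman and M.~I. Weinstein. Continuum Schroedinger operators for sharply terminated graphene-like structures. {\em Comm. Math. Phys.}, 380:853--945, 2020.

\bibitem{FK} N.~Filonov and F.~Klopp. Absolute continuity of the spectrum of a Schr\"odinger operator with a potential which is periodic in some directions and decays in others. {\em Doc. Math.}, 9:107--121, 2004.

\bibitem{HK} R.~Hempel and M.~Kohlmann. A variational approach to dislocation problems for periodic Schr\"odinger operators. {\em J. Math. Anal. Appl.}, 381:166--178, 2011.

\bibitem{HR} V.~Hoang and M.~Radosz. Absence of bound states for waveguides in two-dimensional periodic structures. {\em J. Math. Phys.}, 55:033506, 2014. arXiv:1111.4578.

\bibitem{HCM} C.-Y. Hou, C.~Chamon, and C.~Mudry. Electron fractionalization in two-dimensional graphenelike structures. {\em Phys. Rev. Lett.}, 98:186809, 2007.

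\bibitem{JR} R.~Jackiw and P.~Rossi. Zero modes of the vortex-fermion system. {\em Nuclear Phys. B}, 190:681--691, 1981.

\bibitem{Kato} T.~Kato. {\em Perturbation Theory for Linear Operators}. Springer, 2nd edition, 1976.

\bibitem{Ke} J.~B. Keller. A theorem on the conductivity of a composite medium. {\em J. Math. Phys.}, 5:548--549, 1964.

\bibitem{Kit} A.~Yu. Kitaev. Unpaired Majorana fermions in quantum wires. {\em Phys.-Usp.}, 44(10S):131--136, 2001.

\bibitem{Kor} E.~Korotyaev. Schr\"odinger operator with a junction of two 1-dimensional periodic potentials. {\em Asymptot. Anal.}, 45:73--97, 2005.

\bibitem{KN} I.~Krichever and N.~Nekrasov. Novikov--Veselov symmetries of the two-dimensional $O(N)$ sigma model. arXiv:2106.14201, 2021.

\bibitem{K93} P.~Kuchment. {\em Floquet Theory for Partial Differential Equations}. Birkh\"auser, 1993.

\bibitem{K01} P.~Kuchment. The mathematics of photonic crystals. In {\em Mathematical Modeling in Optical Science}, pages 207--272. SIAM, 2001.

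\bibitem{MR} S.~Montiel and A.~Ros. Schr\"odinger operators associated to a holomorphic map. In {\em Global Differential Geometry and Global Analysis}, Lecture Notes in Math. 1481, pages 147--174. Springer, 1991.

\bibitem{Mou} T.~Moutard. Sur la construction des \'equations de la forme $\frac1z\frac{\partial^2z}{\partial x\partial y}=\lambda(x,y)$ qui admettent une int\'egrale g\'en\'erale explicite. {\em J. \'Ecole Polytechnique}, 45:1--11, 1878.

\bibitem{Mum} D.~Mumford. Theta characteristics of an algebraic curve. {\em Ann. Sci. \'Ecole Norm. Sup. (4)}, 4:181--192, 1971.

\bibitem{NP} S.~A. Nazarov and B.~A. Plamenevsky. {\em Elliptic Problems in Domains with Piecewise Smooth Boundaries}. de Gruyter, 1994.

\bibitem{NS} K.~Nomizu and T.~Sasaki. {\em Affine Differential Geometry}. Cambridge University Press, 1994.

\bibitem{TT} I.~A. Taimanov and S.~P. Tsarev. Two-dimensional Schr\"odinger operators with fast decaying potential and multidimensional $L_2$-kernel. {\em Russian Math. Surveys}, 62:631--633, 2007.

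\bibitem{Th} L.~E. Thomas. Time dependent approach to scattering from impurities in a crystal. {\em Comm. Math. Phys.}, 33:335--343, 1973.

\end{thebibliography}

\end{document}
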